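\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\go}{\mathring{\gamma}}
\newcommand{\no}{\mathring{\nabla}}
\newcommand{\vo}{\mathrm{vol}_{\mathring{\gamma}}}
\newcommand{\et}{\boldsymbol{\eta}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\title{Stable null singularities with no continuous extension in vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct solutions to the Einstein vacuum equations, without symmetry, that end at a null boundary, no open piece of which is crossed by a continuous extension of the metric. They arise from characteristic data whose shear, relative to a logarithmic affine parameter, is square integrable but not integrable. The weak null singularities of Luk, which do admit continuous extensions, correspond to integrable shear. We prove existence up to the null boundary whenever the shear has a square integrable monotone majorant, and show that this condition is sharp. Inextendibility holds for an open set of such data, and for Baire generic data in a natural subclass. The existence proof uses one weighted energy estimate for a first order symmetric hyperbolic system and needs no elliptic estimates. The obstruction to extensions comes from Stokes' theorem on null hypersurfaces.
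\end{abstract}

\tableofcontents

\section{Introduction}

There are two classical descriptions of the singular boundary of a solution to the Einstein vacuum equations
\begin{align}\label{EVE}
\mathrm{Ric}(g)=0.
\end{align}
In the first \cite{BKL}, the boundary is spacelike and observers who reach it are infinitely deformed. In the second, which came from the study of Cauchy horizons inside black holes \cite{PI,Or}, the boundary is null. The curvature still blows up, but the tidal deformation stays finite and the metric extends continuously. Such singularities are called \emph{weak}. The distinction is the one that matters for the $C^0$ formulation of strong cosmic censorship.

The strength of a null singularity is governed by the shear of the null hypersurfaces that run into it. On one of them, write the affine distance to the boundary as $e^{-v}$, and let $s$ be the shear relative to $\partial_v$. The model behavior is
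\begin{align}\label{model}
|s|\sim v^{-p},\qquad v\to\infty.
\end{align}
The results closest to ours fall into four groups.
\begin{enumerate}
\item {\bf Local constructions.} Ori and Flanagan \cite{OF} found analytic vacuum weak null singularities with the full number of free functions. Luk \cite{Lu2} constructed smooth, stable ones without symmetry. He assumes that the shear is integrable, which for \eqref{model} means $p>1$. See \cite{SSW} for a recent version with matter.

\item {\bf Black hole interiors.} Following the spherically symmetric work \cite{Da}, Dafermos and Luk \cite{DL} proved that the Kerr Cauchy horizon is $C^0$-stable under perturbations with integrable decay. That it becomes a weak null singularity was shown in \cite{Gu,LS}; see also the preprint \cite{OA}.

\item {\bf Slow decay with matter.} For a charged or massive scalar field in spherical symmetry, Van de Moortel \cite{VdM} proved that a null boundary persists for all decay rates $p>\frac12$. Kehle and Van de Moortel \cite{KV} showed that the field can be unbounded there when $p\le1$. They announced that the resulting ``null contraction'' singularity has no continuous extension within a spherically symmetric class, and left unrestricted extensions open.

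\item {\bf Inextendibility.} Sbierski \cite{Sb1,Sb2} proved the $C^0$-inextendibility of the spacelike Schwarzschild singularity. For weak null singularities, he ruled out Lipschitz extensions \cite{Sb3}. Continuous extensions across a null boundary need not respect the double null coordinates \cite{CS}, so a degeneration in these coordinates does not by itself exclude them.
\end{enumerate}

\subsection{Goal and motivation}

Stronger null singularities occur in explicit solutions, such as plane waves. However, to our knowledge, every null singularity that has been shown to be \emph{stable} in vacuum is weak. Our goal is to decide whether this is forced by the equations, and we show that it is not. In the range $\frac12<p\le1$ the boundary remains null and its sections keep a positive area, but they can be infinitely stretched in one direction and crushed in the other. This behavior is stable, and it excludes continuous extensions in any coordinates.

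The range is a natural one, since $\int|s|^2dv$ is the flux of gravitational energy entering the Raychaudhuri equation. Thus $p>\frac12$ is the finite energy condition. Like \cite{Lu2}, our results are local: the shear is prescribed on a hypersurface that already reaches the boundary. We do not prove that these singularities form from data on an event horizon or from asymptotically flat data.

\subsection{Brief framework}

Let $(S,\go)$ be a closed, connected, oriented Riemannian surface with Levi-Civita connection $\no$. On $[0,\lambda]\times[1,\infty)\times S$ we consider metrics in double null gauge,
\begin{align}\label{metric}
g=-2\Omega^2(du\otimes dv+dv\otimes du)+\gamma_{ab}(d\theta^a-b^adv)\otimes(d\theta^b-b^bdv).
\end{align}
The future directed null vector fields $L=\partial_v+b$ and $\ul L=\partial_u$ generate the level sets $H_u$ of $u$ and $\ul H_v$ of $v$, respectively. We write $\nabla$ for the projection of the connection $D$ of $g$ to the sections $H_u\cap\ul H_v$. The second fundamental forms of the sections are
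\[
k=\tfrac12\mathcal L_L\gamma=s+\tfrac12h\gamma,\qquad \ul k=\tfrac12\mathcal L_{\ul L}\gamma=\ul s+\tfrac12\ul h\gamma,
\]
where $s,\ul s$ are traceless.

Let $F(u,v):(TS,\go)\to(TS,\gamma)$ be an orientation preserving isometry. It takes a local oriented $\go$-orthonormal frame $\mathring e_A$ to a $\gamma$-orthonormal frame $e_A=F\mathring e_A$. We require that
\begin{align}\label{frame}
\nabla_{\ul L}e_A=0\quad\text{everywhere},\qquad \nabla_Le_A=0\quad\text{on }H_0.
\end{align}
Through its components in this frame, a tensor tangent to the sections is regarded as a tensor on the fixed surface $(S,\go)$, with the same pointwise norm. The only exceptions are $b$ and $F$, which are measured directly with $\go$.

\subsection{Characteristic data with slowly decaying shear}

We pose data on $H_0$ and $\ul H_1$, in the gauge $\Omega^2=e^{-v}$ on $H_0\cup\ul H_1$ and $b=0$ on $H_0$. The free data are $s$ on $H_0$, $\ul s$ on $\ul H_1$, and the values of $F,h,\ul h$ and the torsion $\eta$ on the corner $H_0\cap\ul H_1$. They are all smooth. The constraints are the ODEs
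\begin{align}
\label{con.v}\partial_vh&=-h-\tfrac12h^2-|s|^2,&\partial_vF&=-Fk&&\text{on }H_0,\\
\label{con.u}\partial_u\ul h&=-\tfrac12\ul h^2-|\ul s|^2,&\partial_uF&=-F\ul k&&\text{on }\ul H_1.
\end{align}

\begin{definition}[Majorant]\label{def:m}
A majorant is a smooth, positive, non-increasing function $m$ on $[1,\infty)$, with $m(1)=1$, such that $e^{v/8}m$ is non-decreasing and $\int_1^\infty m^2dv<\infty$. We set
\[
M(v)=1+\int_1^vm\,dv',\qquad M_s(v)=1+\int_1^v\sup_S|s(0,v',\cdot)|\,dv'.
\]
\end{definition}

For example, $m=(\frac{v+7}{8})^{-p}$ is a majorant with $M(\infty)=\infty$ if $\frac12<p\le1$.

\begin{definition}[Admissible data]\label{def:data}
Let $\cS_m$ be the space of smooth, symmetric, traceless tensors $s$ on $H_0$ such that
\[
\sup_{H_0}\,m^{-1}\big(|\no^js|+|\no^j\partial_vs|\big)<\infty,\qquad j\ge0.
\]
These seminorms, together with the $C^j$ seminorms on compact sets, make $\cS_m$ a Fr\'echet space. Let $\cS_m^0$ be the closure of the compactly supported elements. A data set is admissible if $s\in\cS_m$ and the solution of \eqref{con.v} exists on all of $H_0$ with $h>-1$. We use the topology of $\cS_m$ for $s$ and the $C^\infty$ topology for the remaining data.
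\end{definition}

Admissibility is an open condition (Lemma \ref{lem:h}). It holds, for instance, if $s\in\cS_m$, $|s|^2<\frac12$, and $h>-1$ on the corner. No smallness is imposed on the other data.

\subsection{Main results}

\begin{theorem}[Existence]\label{thm:exist}
Let $m$ be a majorant. For every admissible data set there are constants $\lambda_0,C>0$ with the following property. For $0<\lambda\le\lambda_0$, there is a unique smooth solution to \eqref{EVE} of the form \eqref{metric} on $[0,\lambda]\times[1,\infty)\times S$ attaining the data. It satisfies
\begin{gather}
\label{est1}|s|\le Cm,\qquad |h|\le Cm^2,\qquad \int_0^\lambda\sup_S|\ul k|\,du\le C\lambda^{1/2}M_s,\qquad C^{-1}\le\frac{\mathrm{vol}_\gamma}{\vo}\le C,\\
\label{est2}|v+2\log\Omega|\le CM^2,\qquad |F|+|F^{-1}|\le Ce^{CM},\qquad |b|\le Ce^{-v/2}.
\end{gather}
The constants $\lambda_0,C$ can be chosen uniformly in a neighborhood of the data.
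\end{theorem}
\begin{proof}
It is given in Section \ref{subsec:proof}, using Propositions \ref{prop:energy} and \ref{prop:improve}.
\end{proof}

We will see that $M^2=o(v)$. Hence, by \eqref{est2}, the generators of every $H_u$ reach $v=\infty$ in finite affine time. We call $\cN=\{v=\infty\}$ the null boundary, and write $\cN_O$ for its part over an open set $O\subset S$.

\begin{remark}[Sharpness]
The condition $\int m^2<\infty$ cannot be dropped. Take $\theta$-independent data on a flat torus, with $|s|=\frac12m\notin L^2$, and with $h=0$, $\eta=0$, $\ul h<0$ on the corner. Then $h\in(-1,0]$ on $H_0$, and integrating \eqref{con.v} gives $\int h\,dv=-\infty$. So $J=\mathrm{vol}_\gamma/\vo$ tends to zero along $H_0$. The solution inherits the symmetry and has vanishing torsion, so \eqref{pl.h} below becomes $\partial_u\partial_vJ=0$. For every small $u>0$, the function $J(u,v)=J(0,v)+J(u,1)-J(0,1)$ would then be negative for large $v$. Thus, no solution exists on a full strip.
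\end{remark}

Let $\cM=(0,\lambda)\times(1,\infty)\times S$. A \emph{$C^0$-extension} is a smooth isometric embedding of $(\cM,g)$ onto a proper subset of a connected $4$-manifold with a continuous Lorentzian metric. Its \emph{future boundary} $\partial^+\cM$ consists of the points $p\notin\cM$ at which a future directed curve in $\cM$ ends, the curve being timelike up to and including $p$ \cite{Sb2}.

\begin{definition}[$C^0$-singular boundary]\label{def:sing}
A $C^0$-extension crosses $\cN_O$ if $\partial^+\cM$ has a non-empty, relatively open subset $\mathcal U$ with the following property. Along every future directed timelike curve in $\cM$ that converges to a point of $\mathcal U$, we have $v\to\infty$ and $\theta$ converges to a point of $O$. We say that $\cN_O$ is $C^0$-singular if no $C^0$-extension crosses it.
\end{definition}

\begin{remark}[Scope of the definition]
Some localization is necessary, because $\cM$ extends smoothly through the edge $\{u=\lambda\}$. The extension is not required to satisfy any equation, and its charts need not be related to $(u,v,\theta)$. On the other hand, the definition concerns open pieces of the boundary. We make no claim about individual boundary points at which, in the extension, the regular edge $\{u=\lambda\}$ accumulates.
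\end{remark}

\begin{theorem}[Stable $C^0$-singularities]\label{thm:open}
Assume that $\int_1^\infty m\,dv=\infty$. Consider admissible data such that
\begin{align}\label{pol}
s(\nu,\nu)\ge c\,m\qquad\text{on }\{u=0,\ v\ge v_1,\ \theta\in O\},
\end{align}
for some $c>0$, $v_1\ge1$, open set $O\subset S$, and smooth $\go$-unit vector field $\nu$ on $O$. Then $\cN_O$ is $C^0$-singular for all sufficiently small $\lambda$. The same holds, with a uniform bound on $\lambda$, for all data in a neighborhood of the given ones.
\end{theorem}

On a torus one can take $O=S$. For generic data, the entire boundary is singular on any surface.

\begin{theorem}[Genericity]\label{thm:generic}
Assume that $\int_1^\infty m\,dv=\infty$, and fix all the data except $s$. The open set of admissible $s\in\cS_m^0$ contains a dense $G_\delta$ subset, for each element of which $\cN=\cN_S$ is $C^0$-singular for all sufficiently small $\lambda$.
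\end{theorem}

Both theorems are proven in Section \ref{sec:inext}.

\begin{remark}[Smooth horizons]
Consider a smooth null hypersurface with compact sections in a vacuum spacetime, for example a piece of the Kerr Cauchy horizon. The data induced just to its past are admissible, and $s=O(e^{-v})$ belongs to $\cS_m^0$. By Theorem \ref{thm:generic}, perturbations of these data with arbitrarily small energy flux turn a piece of the hypersurface into a $C^0$-singular boundary.
\end{remark}

\subsection{Method of proof}

If the shear is not integrable, the metrics $\gamma$ degenerate, and the transversal shear $\ul s$ grows like $M(v)$. So there is no fixed geometry of the sections with which the solution can be compared. What we use instead is that all these losses are subexponential, while each angular derivative comes with a factor $\Omega\approx e^{-v/2}$.

{\it Step 1. A crude estimate at high order.} We replace $\ul L$ by $v^{-1}\ul L$ and rescale the frame conformally. Because $m\in L^2$, all connection and curvature components then tend to zero, except for one which tends to a constant. The structure and Bianchi equations form a symmetric hyperbolic system, as in \cite{Fr,CCW}. As in \cite{AF}, we work in a parallelly propagated frame, commute with background derivatives, and absorb the linear terms by a large weight that is common to all orders. This bounds $N$ angular derivatives by $Ce^{2Av}$, where $A$ does not depend on $N$.

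{\it Step 2. Sharp estimates at low order.} By interpolation, a few angular derivatives cost only $e^{\delta v}$, with $\delta$ small for $N$ large. This device is due to Rodnianski and Speck \cite{RS} for spacelike singularities; see also \cite{FRS}. The angular terms in the equations are therefore exponentially small. What remains is the system for colliding plane waves, which we integrate directly.

{\it Step 3. Inextendibility.} In a boundary chart of a continuous extension, the hypersurfaces $\ul H_v$ are uniformly Lipschitz graphs. Graphs of this kind, in the spacelike case, were used in \cite{Sb1,Sb2}. The area form of the sections defines on each graph a $3$-form that is bounded below. The unbounded distortion provides primitives of an area form whose $\gamma$-norm tends to zero. This contradicts Stokes' theorem.

\section{The vacuum equations as a symmetric hyperbolic system}\label{sec:eq}

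\subsection{The null structure and Bianchi equations}

Let $e_3=\Omega^{-1}\ul L$ and $e_4=\Omega^{-1}L$. We use the Ricci coefficients $\chi,\ul\chi,\eta,\ul\eta,\omega,\ul\omega$ and the curvature components $\alpha,\beta,\rho,\sigma,\ul\beta,\ul\alpha$, with the conventions and equations of \cite[Section 2.2]{Lu1}. In particular,
\[
k=\Omega\chi,\quad \ul k=\Omega\ul\chi,\quad \eta+\ul\eta=2\nabla\log\Omega,\quad \omega=-\tfrac12e_4\log\Omega,\quad\ul\omega=-\tfrac12e_3\log\Omega.
\]
We write $\et$ for either of $\eta,\ul\eta$, and $K$ for the Gauss curvature of $\gamma$. The symbol $\star$ denotes a linear combination, with numerical coefficients, of contractions with the metric and the area form.

The $1$-form $\mathcal A(W)=g(D_We_1,e_2)-\go(\no_{d\theta(W)}\mathring e_1,\mathring e_2)$ does not depend on the choice of $\mathring e_A$, and $\mathcal A(\ul L)=0$. Put $a_A=\mathcal A(e_A)$ and $\tau=\mathcal A(e_4)$. On frame components,
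\begin{align}\label{cov}
\nabla_{\ul L}=\partial_u,\qquad\nabla_L=\partial_v+\no_b+\Omega\tau\star,\qquad\nabla_A=\no_{e_A}+a_A\star.
\end{align}
The commutators $[\ul L,e_A]$ and $[\ul L,L]$ give
\begin{align}\label{eq.F}
\partial_uF=-F\ul k,\qquad\partial_ub=\Omega^2F\star\et.
\end{align}
Next, $d\mathcal A(\ul L,W)=\ul L(\mathcal A(W))-\mathcal A([\ul L,W])$. The left side is the curvature of the bundle spanned by $e_1,e_2$, since the reference term is pulled back from $S$. It equals $g(R(\ul L,W)e_1,e_2)$ up to products of the normal parts of $D_{\ul L}e_A$ and $D_We_B$. Taking $W=e_A$ and $W=L$, we obtain, for numerical constants $c_1,c_2$,
\begin{align}\label{eq.a}
\nabla_3a=c_1{}^*\ul\beta+\ul\chi\star(\et,a),\qquad\nabla_3\tau=2\ul\omega\tau+c_2\sigma+\et\star(\et,a).
\end{align}
The Ricci coefficients satisfy
\begin{align}\label{eq.Gamma}
\begin{aligned}
\nabla_3\ul\chi&=-\ul\alpha-2\ul\omega\,\ul\chi+\ul\chi\star\ul\chi,&\nabla_4\chi&=-\alpha-2\omega\chi+\chi\star\chi,\\
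\nabla_3\ul\eta&=\ul\beta+\ul\chi\star\et,&\nabla_4\eta&=-\beta+\chi\star\et,\\
\nabla_3\omega&=\tfrac12\rho+2\omega\ul\omega+\et\star\et,\qquad&\nabla_4\ul\omega&=\tfrac12\rho+2\omega\ul\omega+\et\star\et.
\end{aligned}
\end{align}
The Bianchi equations split into the pairs $(\Psi_1,\Psi_2)=(\alpha,\beta)$, $(\beta,(\rho,\sigma))$, $((\rho,\sigma),\ul\beta)$, $(\ul\beta,\ul\alpha)$. After multiplying $\Psi_1,\Psi_2$ by positive constants, each pair satisfies
\begin{align}\label{eq.Psi}
\nabla_3\Psi_1+B^A\nabla_A\Psi_2=\Gamma\star\Psi,\qquad\nabla_4\Psi_2+(B^A)^T\nabla_A\Psi_1=\Gamma\star\Psi.
\end{align}
Here $\Gamma$ and $\Psi$ stand for Ricci coefficients and curvature components, and $B$ is built from the metric and the area form.

For the low order estimates, we also use the remaining structure equations. Let $\mathcal E$ denote any linear combination of $K,\nabla\et,\et\star\et,\et\star a$. Let $\mathcal E'$ denote any linear combination of $\nabla\beta,\nabla\ul\beta,\et\star\beta,\et\star\ul\beta$. The Gauss equation and the equation for $\mathrm{curl}\,\eta$ give
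\begin{align}\label{pl.rho}
\Omega^2\rho,\ \Omega^2\sigma=k\star\ul k+\Omega^2\mathcal E.
\end{align}
The powers of $\Omega$ in the next equations remove $\omega,\ul\omega$ from the coefficients:
\begin{gather}
\label{pl.h}\partial_uh+\ul hh=\Omega^2\mathcal E,\qquad L\ul h+h\ul h=\Omega^2\mathcal E,\\
\label{pl.s}\partial_us+\tfrac12\ul hs+\tfrac12h\ul s=\Omega^2\mathcal E,\qquad\nabla_L\ul s+\tfrac12h\ul s+\tfrac12\ul hs=\Omega^2\mathcal E,\\
\label{pl.om}\partial_u(\Omega\omega),\ \partial_u(\Omega\tau),\ L(\Omega\ul\omega)=k\star\ul k+\Omega^2\mathcal E,\\
\label{pl.al}\begin{aligned}
\partial_u(\Omega^2\alpha)+\tfrac12\ul h\,\Omega^2\alpha&=s\star(\Omega^2\rho,\Omega^2\sigma)+\Omega^3\mathcal E',\\
\nabla_L(\Omega^2\ul\alpha)+\tfrac12h\,\Omega^2\ul\alpha&=\ul s\star(\Omega^2\rho,\Omega^2\sigma)+\Omega^3\mathcal E'.
\end{aligned}
\end{gather}
Finally, the Codazzi equations, combined with \eqref{eq.Gamma} and $\ul\eta=2\nabla\log\Omega-\eta$, read
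\begin{gather}
\label{Cod}\Omega\beta=\nabla\star k+k\star\et,\qquad\Omega\ul\beta=\nabla\star\ul k+\ul k\star\et,\\
\label{eq.eta}\nabla_L\eta=k\star\eta+k\star\nabla\log\Omega+\nabla\star k.
\end{gather}

\subsection{The rescaled system}\label{subsec:resc}

From here until the end of Section \ref{sec:constr}, we replace $u$ by $u/\lambda$, where $\lambda\le1$. Thus $u\in[0,1]$, and
\[
\Omega=\ep(v):=\lambda^{1/2}e^{-v/2}\qquad\text{on }H_0\cup\ul H_1.
\]
Assign to each quantity a dimension $d$ and a boost weight $j$:
\[
\begin{array}{c|cccccccc}
&\chi,\omega,\tau&\et,a&\ul\chi,\ul\omega&\alpha&\beta&\rho,\sigma&\ul\beta&\ul\alpha\\\hline
(d,j)&(1,1)&(1,0)&(1,-1)&(2,2)&(2,1)&(2,0)&(2,-1)&(2,-2)
\end{array}
\]
The operators $\nabla_4,\nabla_A,\nabla_3$ add $(1,1),(1,0),(1,-1)$, respectively. All of \eqref{eq.a}--\eqref{eq.Psi} are homogeneous for this grading. Define
\[
\mu=\Omega v^{-1/2},\qquad[\xi]=\mu^dv^{j/2}\xi,\qquad\widetilde F=\ep^{-1/2}\mu F,\qquad\widetilde b=\ep^{-1/2}b.
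\]
For example, $[\chi]=k$, $[\ul\chi]=\ul k/v$, $[\omega]=\Omega\omega$, $[\alpha]=\Omega^2\alpha$ and $[\ul\alpha]=\Omega^2\ul\alpha/v^2$. On $H_0$ we have $[\omega]=\frac14$. We collect the unknowns in $Z=(X,Y)$, where
\begin{align*}
X&=\big(\widetilde F,\widetilde b,[a],[\tau],[\ul\chi],[\ul\eta],[\omega]-\tfrac14,[\alpha],[\beta],[\rho],[\sigma],[\ul\beta]\big),\\
Y&=\big([\chi],[\eta],[\ul\omega],[\beta],[\rho],[\sigma],[\ul\beta],[\ul\alpha]\big).
\end{align*}
The curvature components in $X$ and $Y$ carry the constants of $\Psi_1$ and $\Psi_2$ in \eqref{eq.Psi}.

\begin{lemma}\label{lem:system}
For a vacuum solution, we have
\begin{align}
\label{sys.X}v^{-1}\partial_uX+\ep^{1/2}B^A\no_{\widetilde F_A}Y&=\ell(Z)+Z\star Z,\\
\label{sys.Y}\partial_vY+\ep^{1/2}\no_{\widetilde b}Y+\ep^{1/2}(B^A)^T\no_{\widetilde F_A}X&=\ell(Z)+Z\star Z.
\end{align}
Here $\widetilde F_A=\widetilde F\mathring e_A$ and $B$ is a universal $\no$-parallel tensor. The linear terms are of the form $\ell=\ell_0+v^{-1}\ell_1$, with $\ell_0,\ell_1$ universal and $\no$-parallel.
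\end{lemma}
\begin{proof}
Differentiating the weights and using \eqref{cov}, we find
\begin{align*}
[\nabla_3\xi]&=v^{-1}\partial_u[\xi]+2d[\ul\omega][\xi],\\
[\nabla_4\xi]&=(\partial_v+\ep^{1/2}\no_{\widetilde b})[\xi]+[\tau]\star[\xi]+\Big(2d[\omega]+\frac{d-j}{2v}\Big)[\xi],\\
[\nabla_A\xi]&=\ep^{1/2}\no_{\widetilde F_A}[\xi]+[a]_A\star[\xi]-\frac d2\big([\eta]+[\ul\eta]\big)_A[\xi].
\end{align*}
Apply $[\,\cdot\,]$ to \eqref{eq.a}--\eqref{eq.Psi}, and note that $[\xi\star\xi']=[\xi]\star[\xi']$. The equations \eqref{eq.F} become
\[
v^{-1}\partial_u\widetilde F=-\widetilde F([\ul\chi]+2[\ul\omega]),\qquad v^{-1}\partial_u\widetilde b=\widetilde F\star[\et].
\]
The product $[\omega]^2$ never occurs, since $\omega$ is only differentiated along $e_3$. Hence, subtracting $\frac14$ from $[\omega]$ creates only linear terms.
\end{proof}

\section{The constraint equations on the initial hypersurfaces}\label{sec:data}

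Fix a majorant $m$ and put $n(v)=\sup_{v'\ge v}M(v')^2/v'$. For every $v_0\le v$ we have $M(v)\le M(v_0)+\sqrt v\,\|m\|_{L^2(v_0,\infty)}$. Therefore $M^2=o(v)$, and $n$ is a non-increasing function that tends to zero. Definition \ref{def:m} also gives $vm\le M\le v$ and $m\ge e^{-v/8}$. Consequently,
\begin{align}\label{weights}
m,\ mM,\ \frac{M}{v},\ \frac{M^2}{v},\ \frac{M^3}{v^2}\le n,\qquad\ep^{1/4}\le m,\qquad\ep\le\lambda^{1/2}m^2.
\end{align}
We write $C_0$ for constants that depend only on $m$, $(S,\go)$ and the data. They are independent of $\lambda$ and locally uniform in the data.

\begin{lemma}\label{lem:h}
The admissible data form an open set. For such data, $|h|\le C_0m^2$ and $|\Omega^2\alpha|\le C_0m$ on $H_0$.
\end{lemma}
\begin{proof}
Choose $v_2$ such that $|s|^2<\frac12$ for $v\ge v_2$, for all nearby data. On $[1,v_2]$, the inequality $h>-1$ persists by continuous dependence. For $v\ge v_2$, the right side of \eqref{con.v} is positive at $h=-1$ and is at most $-h$. So the solution is global and stays above $-1$.

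Next, $\partial_vh+(1+\frac h2)h=-|s|^2$ with $1+\frac h2\ge\frac12$. Since $m(v')^2\le e^{(v-v')/4}m(v)^2$ for $v'\le v$,
\[
|h|\le C_0e^{-v/2}+C_0\int_1^ve^{-(v-v')/2}m(v')^2dv'\le C_0m^2.
\]
Finally, the equation for $\nabla_4\chi$ gives $\Omega^2\alpha=-\partial_vs-(1+h)s$ on $H_0$.
\end{proof}

\begin{lemma}\label{lem:data}
For every integer $i\ge0$ and every $\delta>0$, uniformly for small $\lambda$,
\[
\|X\|_{C^i(S)}+\|F\|_{C^i(S)}+\|F^{-1}\|_{C^i(S)}\le C_{i,\delta}e^{\delta v}\quad\text{on }H_0,\qquad\|Z\|_{C^i(S)}\le C_i\quad\text{on }\ul H_1.
\]
Moreover, $|\eta|\le C_0$ and $|\ul k|\le C_0\lambda$ on $\ul H_1$. All the constants are locally uniform in the data.
\end{lemma}
\begin{proof}
The rescaling of $u$ multiplies $[\xi]$ by $\lambda^{(d-j)/2}\le1$ and $\widetilde F$ by $\lambda^{1/4}$. It does not change $F$, $\eta$ or $b$. Before rescaling, \eqref{con.u} is solvable on a fixed short interval, and all quantities on that part of $\ul H_1$ are smooth and determined by the data. This gives the claims on $\ul H_1$, once we note that $b=O(\lambda)$ there. It also reduces the claim on $H_0$ to $\lambda=1$.

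Call a tensor on $H_0$ \emph{tempered} if each of its $\no$-derivatives is $O(e^{\delta v})$ for every $\delta>0$. Products and $\no$-derivatives of tempered tensors are tempered. Suppose that $\partial_vf=Pf+Q$, with $P,Q$ tempered and $|P|\le C_0m$. Then $f$ is tempered, by induction on the number of derivatives, because the propagator is bounded by $e^{C_0M}$.

Differentiating \eqref{con.v}, we see that $\partial_v\no^ih+(1+h)\no^ih$ is a polynomial in derivatives of $s$ and lower derivatives of $h$. As $1+h>0$, induction shows that $h$ is tempered. Hence, so are $k$, $F$ and $F^{-1}$, and also $a$ and $K$, which are polynomials in $F^{\pm1},\no F,\no^2F$.

On $H_0$ we have $b=0$, $\tau=0$ and $\ul\eta=-\eta$. Now \eqref{eq.eta} shows that $\eta$ is tempered, and the second equations in \eqref{pl.h}, \eqref{pl.s} show that $\ul k$ is tempered. The curvature components in $X$ are then tempered by \eqref{pl.rho}, \eqref{Cod} and the formula for $\Omega^2\alpha$ in the previous proof.
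\end{proof}

\section{Construction of the solution up to the null boundary}\label{sec:constr}

\subsection{Bootstrap assumptions}

Consider a smooth solution on $[0,1]\times[1,V)\times S$ which attains admissible data and satisfies
\begin{align}\label{Boot}
|Z|\le C_*n(v),\qquad\|Z\|_{C^1(S)}\le\ep^{-1/4},\qquad|\ul h|\le1.
\end{align}
The constant $C_*\ge1$ will be chosen in terms of the data. In this section, constants denoted by $C$ may depend on $C_*$ and on the number of derivatives, while constants denoted by $C_0$ do not depend on $C_*$. Neither depends on $\lambda$ or $V$.

\subsection{Weighted energy estimates}

\begin{proposition}\label{prop:energy}
There is a universal constant $A\ge1$ such that, for every integer $N\ge1$, the assumptions \eqref{Boot} imply
\begin{align}\label{high}
\|Z(u,v)\|_{H^N(S)}\le Ce^{2Av}\le C\ep^{-4A}.
\end{align}
\end{proposition}
\begin{proof}
Let $\mathcal X_r=\sum_{i\le r}\int_S|\no^iX|^2\vo$, and define $\mathcal Y_r$ in the same way. We use the Moser inequalities on $(S,\go)$: for $i\le r$ and a vector field $W$,
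\begin{gather*}
\|f\star f'\|_{H^r}\le C_r\big(\|f\|_{L^\infty}\|f'\|_{H^r}+\|f\|_{H^r}\|f'\|_{L^\infty}\big),\\
\|[\no^i,\no_W]f\|_{L^2}\le C_r\big(\|W\|_{C^1}\|f\|_{H^r}+\|W\|_{H^r}\|f\|_{C^1}\big).
\end{gather*}

\noindent{\it Step 1.} Apply $\no^i$, $i\le N+1$, to \eqref{sys.X}, \eqref{sys.Y}. Multiply by $2\no^iX$ and $2\no^iY$, add, and integrate over $S$. Up to the factor $\ep^{1/2}$, the top order terms are
\[
2\widetilde F_A\langle\no^iX,B^A\no^iY\rangle+\widetilde b\,|\no^iY|^2,
\]
where $\widetilde F_A,\widetilde b$ act as derivations. We integrate these by parts. The resulting terms and the commutators are bounded by $C_N\ep^{1/2}\|Z\|_{C^1}\|Z\|_{H^{N+1}}^2$. By \eqref{Boot} and \eqref{weights},
\[
\ep^{1/2}\|Z\|_{C^1}\le\ep^{1/4}\le n.
\]
The quadratic terms contribute at most $C_NC_*n\|Z\|^2_{H^{N+1}}$. The linear terms commute with $\no^i$, so they contribute at most $A\|Z\|^2_{H^{N+1}}$, with $A$ independent of $N$. Hence,
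\begin{align}\label{en1}
v^{-1}\partial_u\mathcal X_{N+1}+\partial_v\mathcal Y_{N+1}\le\Lambda(\mathcal X_{N+1}+\mathcal Y_{N+1}),\qquad\Lambda(v)=A+C_NC_*n(v).
\end{align}
At order $N$ we estimate the two equations separately, treating the terms with $B$ as sources. After enlarging $A$ by a universal factor and enlarging $C_N$, this gives
\begin{align}\label{en2}
v^{-1}\partial_u\mathcal X_N\le\Lambda(\mathcal X_N+\mathcal Y_{N+1}),\qquad\partial_v\mathcal Y_N\le\Lambda(\mathcal Y_N+\mathcal X_{N+1}).
\end{align}

\noindent{\it Step 2.} Extend $\Lambda$ by $\Lambda(1)$ on $[0,1]$, and set $\Phi(v)=\int_0^v\Lambda\,dv'$. Since $\Lambda$ is non-increasing and $n\to0$, we have $\Phi\ge v\Lambda$ and $\Phi=Av+o(v)$. With $w=e^{-(1+u)\Phi(v)}$, \eqref{en1} yields
\[
\partial_u(v^{-1}w\mathcal X_{N+1})+\partial_v(w\mathcal Y_{N+1})\le w\Big(\Lambda-\frac\Phi v\Big)\mathcal X_{N+1}-uw\Lambda\mathcal Y_{N+1}\le0.
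\]
Integrate over $[0,u]\times[1,v]$. The fluxes through the initial hypersurfaces are bounded, by Lemma \ref{lem:data} and $\Phi\ge v$. Therefore,
\[
\int_1^v\mathcal X_{N+1}(u,v')\,dv'+\int_0^u\mathcal Y_{N+1}(u',v)\,du'\le Cve^{2\Phi(v)}.
\]
We insert this into \eqref{en2} and apply Gr\"onwall's inequality, in $u$ for $\mathcal X_N$ and in $v$ for $\mathcal Y_N$. Both integrating factors are at most $e^{\Phi(v)}$. We conclude that $\mathcal X_N+\mathcal Y_N\le Cv^2e^{3\Phi}\le Ce^{4Av}$.
\end{proof}

\subsection{Decay of the angular terms}

Let $N\ge5$ and $\delta=5(4A+1)/N$. We combine \eqref{high} with
\[
\|f\|_{C^3}\le C\|f\|_{H^5}\le C\|f\|_{L^2}^{1-5/N}\|f\|_{H^N}^{5/N}.
\]
For any component $f$ of $Z$ and $0\le r\le1$, this gives the implication
\begin{align}\label{interp}
|f|\le C\ep^r\quad\Longrightarrow\quad\|f\|_{C^3(S)}\le C\ep^{r-\delta}.
\end{align}
We write $O(\ep^{r-})$ for a quantity bounded by $C\ep^{r-c\delta}$, where $c$ is a number independent of $N$. This notation is used finitely many times, so we can fix a universal $N$ such that $c\delta\le\frac18$ throughout. Powers of $v$ and factors $e^{Cvn(v)}$, $e^{C\int_1^vn}$ are all $O(\ep^{0-})$, because $n\to0$.

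\begin{lemma}\label{lem:ang}
Assume \eqref{Boot}. If $\lambda$ is sufficiently small, depending on $C_*$ and the data, then
\begin{gather}
\label{ang1}\Omega^2|\mathcal E|+\Omega^3|\mathcal E'|+|b|\le\ep,\qquad\|Z\|_{C^1(S)}\le\tfrac12\ep^{-1/4},\\
\label{ang2}|\widetilde F|+|\widetilde b|+|[a]|+|[\eta]|+|[\ul\eta]|+|[\beta]|+|[\ul\beta]|\le\ep^{1/4}.
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{interp} with $r=0$, we have $\|Z\|_{C^3}=O(\ep^{0-})$. Since
\[
\log(\Omega/\ep)=-2v\int_0^u[\ul\omega]\,du',
\]
it follows from this and \eqref{Boot} that $\Omega,\mu=O(\ep^{1-})$ and $\|\no\log\Omega\|_{C^2}=O(\ep^{0-})$.

The equation $\partial_uF=-vF[\ul\chi]$ has a propagator bounded by $e^{Cvn}$. Differentiating it up to three times and using Lemma \ref{lem:data}, we obtain $\|F^{\pm1}\|_{C^3}=O(\ep^{0-})$. In view of \eqref{cov},
\[
a,\quad K,\quad\nabla\log\Omega,\quad\nabla k,\quad\nabla\ul k=O(\ep^{0-}).
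\]
Next, integrate \eqref{eq.eta} along $L$, starting from $\ul H_1$. Its coefficient is bounded by $Cn$ and its source is $O(\ep^{0-})$. Hence, $\eta=O(\ep^{0-})$, and the same holds for $\ul\eta$. By \eqref{Cod}, it also holds for $\Omega\beta$ and $\Omega\ul\beta$.

It follows that $[a],[\et],[\beta],[\ul\beta]=O(\ep^{1-})$. By \eqref{interp}, their $C^1$ norms obey the same bound. Undoing the weights gives
\[
\Omega^2\nabla\et,\quad\Omega^3\nabla\beta,\quad\Omega^3\nabla\ul\beta=O(\ep^{2-}).
\]
Thus, $\Omega^2\mathcal E$ and $\Omega^3\mathcal E'$ are $O(\ep^{2-})$. So is $b$, by \eqref{eq.F}, while $\widetilde F=O(\ep^{1/2-})$. Each of these bounds is better than the claimed one by a factor $\ep^{1/8}\le\lambda^{1/16}$, which absorbs the constants for small $\lambda$.
\end{proof}

\subsection{Improvement of the bootstrap assumptions}

\begin{proposition}\label{prop:improve}
Assume \eqref{Boot}, with $\lambda$ as in Lemma \ref{lem:ang}. Then
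\begin{gather}
\label{low1}|h|\le C_0m^2,\qquad|\ul h|\le C_0\lambda^{1/2},\qquad|s|\le C_0m,\qquad|\ul s|\le C_0\lambda^{1/2}M_s,\\
\label{low2}|\Omega^2\rho|+|\Omega^2\sigma|+|\Omega\omega-\tfrac14|+|\Omega\tau|\le C_0mM,\qquad|\Omega\ul\omega|\le C_0M^2,\\
\label{low3}|\Omega^2\alpha|\le C_0m,\qquad|\Omega^2\ul\alpha|\le C_0M^3.
\end{gather}
In particular, $|Z|\le C_0n(v)$.
\end{proposition}
\begin{proof}
By \eqref{ang1} and \eqref{weights}, all the error terms in \eqref{pl.rho}--\eqref{pl.al} are bounded by $\ep\le\lambda^{1/2}m^2$. The initial values are controlled by Lemmas \ref{lem:h} and \ref{lem:data}.

Since $|\ul h|\le1$, the first equation in \eqref{pl.h} gives $|h|\le C_0m^2$. Hence, $h$ is integrable along $L$, and the second equation gives $|\ul h|\le C_0\lambda^{1/2}$.

Let $y(v)$ and $\ul y(v)$ be the suprema of $|s|$ and $|\ul s|$ over $\ul H_v$. Integrating \eqref{pl.s}, we find
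\[
y(v)\le C_0\Big(\sup_S|s(0,v,\cdot)|+m^2\ul y(v)+m^2\Big),\qquad\ul y(v)\le C_0\lambda^{1/2}\Big(1+\int_1^vy\,dv'\Big).
\]
Therefore, $\ul y(v)\le C_0\lambda^{1/2}\big(M_s(v)+\int_1^vm^2\ul y\,dv'\big)$. As $m^2$ is integrable and $M_s$ is non-decreasing, Gr\"onwall's inequality yields $\ul y\le C_0\lambda^{1/2}M_s$. Since $M_s\le C_0M$ and $mM\le n(1)$, we also get $y\le C_0m$. This proves \eqref{low1}.

It follows that $|k\star\ul k|\le C_0mM$. Now \eqref{low2} follows from \eqref{pl.rho}, \eqref{pl.om} and $\int_1^vmM\le\frac12M^2$. The sources in \eqref{pl.al} are bounded by $C_0m^2M\le C_0m$ and $C_0mM^2$, respectively. Integrating them gives \eqref{low3}.

Finally, $[\ul\chi],[\ul\omega],[\rho],[\sigma]$ carry an additional factor $v^{-1}$, and $[\ul\alpha]$ carries a factor $v^{-2}$. So \eqref{low1}--\eqref{low3}, \eqref{ang2} and \eqref{weights} bound every component of $Z$ by $C_0n$.
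\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}}\label{subsec:proof}

We use the following local result \cite{Re,Lu1,CCW}. Smooth characteristic data, satisfying the constraints on two transversally intersecting null hypersurfaces with compact sections, have a smooth vacuum development in a future neighborhood of the whole of both hypersurfaces. It is unique in the gauge \eqref{metric}. In particular, by compactness, a smooth solution on $[0,1]\times[1,V]\times S$ continues to a slightly larger $V$. The case $V=1$ is included.

Choose $C_*$ to be twice as large as the constants $C_0$ in Proposition \ref{prop:improve} and the bound for $|Z|$ on $\ul H_1$ in Lemma \ref{lem:data}. Then choose $\lambda_0$ so small that Lemma \ref{lem:ang} applies, $C_0\lambda_0^{1/2}\le\frac12$, and \eqref{Boot} holds strictly on $\ul H_1$. Let $V>1$ be maximal such that the solution exists and satisfies \eqref{Boot} for $v<V$, and suppose that $V<\infty$.

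Proposition \ref{prop:energy} holds for every $N$, so all angular derivatives of $Z$ are bounded for $v<V$. We claim that the same is true for $\partial_u^i\partial_v^jZ$, and argue by induction on $r=i+j$. The system \eqref{sys.X}, \eqref{sys.Y} expresses all derivatives of order $r$, except $\partial_v^rX$ and $\partial_u^rY$, in terms of angular derivatives of lower order ones. The two exceptions satisfy linear transport equations, along $\partial_u$ and $L$ respectively. The coefficients and sources of these equations are already controlled, and their initial values are smooth. This proves the claim.

The equations for $\log\Omega$ and $F$ now show that $g$ extends smoothly and non-degenerately to $v=V$. By Lemma \ref{lem:ang} and Proposition \ref{prop:improve}, all three inequalities in \eqref{Boot} are strict there. The local result contradicts the maximality of $V$. Hence, $V=\infty$.

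The first three bounds in \eqref{est1} follow from \eqref{low1}, since $|\ul k|\,du$ is invariant under the rescaling of $u$. For the fourth, $\log(\mathrm{vol}_\gamma/\vo)$ has $u$-derivative $\ul h$, and its $v$-derivative on $H_0$ is $h$. The bounds \eqref{est2} follow from \eqref{low2}, from the equations for $F$ in \eqref{con.v} and \eqref{eq.F}, and from \eqref{ang1}. All the constants are locally uniform in the data. \qed

\section{Inextendibility: Proof of Theorems \ref{thm:open}, \ref{thm:generic}}\label{sec:inext}

We return to the original coordinate $u\in[0,\lambda]$. For a $1$-form $\varpi$ on $S$, we write $|\varpi|_{\gamma(u,v)}=|F(u,v)^T\varpi|$ for its norm in the metric $\gamma(u,v)$.

\subsection{Causal structure and boundary charts}

Along a future directed causal curve we have $\dot u,\dot v\ge0$ and $|\dot\theta-b\dot v|_\gamma\le\Omega(\dot u+\dot v)$. By \eqref{est2} and $M^2=o(v)$,
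\begin{align}\label{drift}
|\dot\theta|_{\go}\le Ce^{-v/4}(\dot u+\dot v).
\end{align}
Hence, $\theta$ converges at both ends of the curve, and it moves by at most $Ce^{-V/4}$ in the region $v\ge V$. The function $u/\lambda-1/v$ is strictly increasing along causal curves, and it changes sign along every inextendible one. So $\cM$ is globally hyperbolic, and the following result of Sbierski applies.

\begin{lemma}[{\cite[Proposition 2.2]{Sb2}}]\label{lem:chart}
Consider a $C^0$-extension of a globally hyperbolic spacetime $\cM$, a point $p\in\partial^+\cM$, and $\delta_0>0$. There is a chart $(x^0,x)\in(-r_0,r_0)\times(-r_1,r_1)^3$, centered at $p$, in which the metric components are $\delta_0$-close to $\mathrm{diag}(-1,1,1,1)$, and there is a Lipschitz function $f$ with $f(0)=0$, such that
\[
\{x^0<f(x)\}\subset\cM,\qquad\{x^0=f(x)\}\subset\partial^+\cM.
\]
The vector field $\partial_{x^0}$ is future directed on $\{x^0<f(x)\}$.
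\end{lemma}

\subsection{An obstruction to continuous extensions}

\begin{proposition}\label{prop:obstr}
Let $\kappa>0$, and let $\lambda$ be so small that $C\lambda^{1/2}\le\kappa$ in \eqref{est1}. Assume that every $\theta_0\in O$ has a neighborhood $O'$, for which there are a sequence $V_j\to\infty$ and smooth $1$-forms $\varpi_j$ on $O'$ with
\begin{align}\label{prim}
d\varpi_j\ge\vo,\qquad e^{\kappa M_s(V_j)}\sup_{O'}|\varpi_j|_{\gamma(0,V_j)}\to0.
\end{align}
Then $\cN_O$ is $C^0$-singular.
\end{proposition}
\begin{proof}
Suppose that an extension crosses $\cN_O$. Take $p\in\mathcal U$ and the chart of Lemma \ref{lem:chart}, with $\delta_0$ a small numerical constant. For $x$ near $0$, the point $(f(x),x)$ lies in $\mathcal U$. So $v\to\infty$ along the timelike line $x^0\mapsto(x^0,x)$, as $x^0\to f(x)$. Let $\theta_0\in O$ be the limit of $\theta$ along the line $x=0$, and take the corresponding $O',V_j,\varpi_j$.

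Since $\partial_u(F^T\varpi_j)=-\ul kF^T\varpi_j$, the third bound in \eqref{est1} and \eqref{prim} give
\begin{align}\label{small}
\epsilon_j:=\sup_{0\le u\le\lambda}\,\sup_{O'}|\varpi_j|_{\gamma(u,V_j)}\to0.
\end{align}

\noindent{\it Step 1. The graphs.} Choose $t_0<0$ close to $0$, and then a small closed ball $\mathcal B$ around $x=0$. We can arrange that $\{t_0\}\times\mathcal B\subset\cM$, and that on this set $v$ is as large, and $\theta$ as close to $\theta_0$, as we wish. By \eqref{drift}, we may then assume that $\theta\in O'$ whenever $x\in\mathcal B$ and $t_0\le x^0<f(x)$.

On the compact set $\{t_0\}\times\mathcal B$, the function $v$ is bounded. Also, $\partial_{x^0}v>0$, because $\partial_{x^0}$ is timelike and $dv$ is null. Hence, for large $j$, there is a unique smooth function $f_j$ on $\mathcal B$ with $t_0<f_j<f$ and $v(f_j(x),x)=V_j$. Its graph is an open piece of $\ul H_{V_j}$, together with its edge. The graph has no timelike tangent vectors, so $|df_j|\le2$.

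Define $\pi_j(x)=\theta(f_j(x),x)\in O'$. On the graph, $dv=0$, so the induced metric is $\gamma(d\theta,d\theta)$. The components of $g$ in the chart are bounded, and therefore $|d\pi_j(w)|_\gamma\le C|w|$ for all $w\in\mathbb R^3$. By \eqref{small},
\begin{align}\label{pull}
|\pi_j^*\varpi_j|\le C\epsilon_j\qquad\text{on }\mathcal B,
\end{align}
in the Euclidean norm.

\noindent{\it Step 2. A lower bound.} At a point of the graph, let $T$ be the multiple of $\partial_u$ with $dx^0(T)=1$. Let $W_1,W_2$ be a Euclidean orthonormal basis of the tangent vectors to the graph that are annihilated by $dx^0$. We have $d\theta(T)=0$ and $\gamma(d\theta(W_A),d\theta(W_B))=g(W_A,W_B)$. Thus,
\[
\big|(\mathrm{vol}_\gamma\wedge dx^0)(W_1,W_2,T)\big|=\sqrt{\det g(W_A,W_B)}\ge\tfrac12.
\]
Since $T$ is null, its spatial part has Euclidean length at most $2$, so $|d^3x(W_1,W_2,T)|\le2$. Moreover, $d\varpi_j\ge\vo\ge C^{-1}\mathrm{vol}_\gamma$ by \eqref{est1}. It follows that
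\[
\pi_j^*(d\varpi_j)\wedge df_j=\zeta_j\,d^3x,\qquad|\zeta_j|\ge c_0>0,
\]
with $c_0$ independent of $j$. The function $\zeta_j$ is continuous, so it has a constant sign on $\mathcal B$.

\noindent{\it Step 3. Stokes' theorem.} Fix a smooth function $\phi\ge0$, not identically zero and supported in the interior of $\mathcal B$. By Step 2 and \eqref{pull},
\[
c_0\int\phi\,d^3x\le\Big|\int\phi\,d(\pi_j^*\varpi_j)\wedge df_j\Big|=\Big|\int d\phi\wedge\pi_j^*\varpi_j\wedge df_j\Big|\le C\epsilon_j.
\]
This contradicts \eqref{small}.
\end{proof}

It remains to find the forms $\varpi_j$, which is a question about the data on $H_0$ alone. If $\vartheta$ is a $1$-form on $S$, independent of $v$, then by \eqref{con.v} its frame components $\xi=F^T\vartheta$ satisfy
\begin{align}\label{eq.xi}
\partial_v\xi=-(s+\tfrac12h)\xi,\qquad|\xi|=|\vartheta|_{\gamma(0,v)}.
\end{align}
Recall from Lemma \ref{lem:h} that $\int_1^\infty|h|\,dv\le C_0$.

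\subsection{Stability}

We prove Theorem \ref{thm:open}. Fix $\theta_0\in O$ and work on a compact neighborhood of it in $O$. In the basis $(\nu,\nu^\perp)$, write
\[
s=\begin{pmatrix}s_1&s_2\\s_2&-s_1\end{pmatrix},\qquad s_1\ge cm,\qquad|s_A|+|\no s_A|\le Cm,\qquad v\ge v_1.
\]
For $\xi=R(\cosh\psi,\sinh\psi)$, equation \eqref{eq.xi} is equivalent to
\begin{align}\label{eq.psi}
\partial_v\psi=s_1\sinh2\psi-s_2,\qquad\partial_v\log R=-s_1\cosh2\psi-\tfrac12h.
\end{align}
Given $V>v_1$, solve the first equation backwards from $\psi(V)=0$. Whenever $c\sinh2|\psi|>C$, the derivative $\partial_v\psi$ has the sign of $\psi$. So $\psi$ exists on $[v_1,V]$ and is bounded independently of $V$. Next,
\[
\partial_v\no\psi=(2s_1\cosh2\psi)\no\psi+O(m),\qquad\no\psi(V)=0.
\]
Therefore,
\[
|\no\psi(v)|\le C\int_v^Vm(v')\,e^{-2c(M(v')-M(v))}dv'\le C.
\]
Solve the second equation in \eqref{eq.psi} forwards from $R(v_1)=1$, and let $\vartheta_V$ be the $1$-form whose frame components are $\xi$. Evaluating at $v=v_1$, we see that $\vartheta_V$ is bounded in $C^1$ and bounded away from zero, uniformly in $V$. Evaluating at $v=V$, we get
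\[
|\vartheta_V|_{\gamma(0,V)}=R(V)\le Ce^{-cM(V)}.
\]

Choose $V_j\to\infty$ such that $\vartheta_{V_j}(\theta_0)$ converges to a covector $\vartheta_\infty\ne0$. Choose a smooth function $y$ with $y(\theta_0)=0$ and $dy\wedge\vartheta_\infty=2\vo$ at $\theta_0$. By the uniform $C^1$ bound, the forms $\varpi_j=y\,\vartheta_{V_j}$ satisfy
\[
d\varpi_j=dy\wedge\vartheta_{V_j}+y\,d\vartheta_{V_j}\ge\vo
\]
on a fixed neighborhood of $\theta_0$, for all large $j$.

Finally, $M_s\le C_0M$ and $M(V_j)\to\infty$. So \eqref{prim} holds with $\kappa=c/(2C_0)$, which does not depend on $\theta_0$. Proposition \ref{prop:obstr} shows that $\cN_O$ is $C^0$-singular for small $\lambda$. Nearby data are admissible and satisfy \eqref{pol} with $c/2$ in place of $c$. The constants that determine $\lambda$ are locally uniform, which gives the last assertion. \qed

\subsection{Genericity}

We prove Theorem \ref{thm:generic}. Cover $S$ by finitely many open sets $O_i$, each compactly contained in a chart with coordinates $(y_i,z_i)$ such that $dy_i\wedge dz_i\ge\vo$ on $O_i$. Let $\mathcal G_{i,j}$ be the set of admissible $s\in\cS_m^0$ such that
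\[
e^{M_s(V)/2}\sup_{O_i}|dz_i|_{\gamma(0,V)}<\frac1j\qquad\text{for some }V\ge j.
\]
If $s$ belongs to all the $\mathcal G_{i,j}$, then \eqref{prim} holds on each $O_i$, with $\kappa=\frac12$ and $\varpi_j=y_i\,dz_i$. Hence, $\cN$ is $C^0$-singular for small $\lambda$. Each $\mathcal G_{i,j}$ is open, by continuous dependence for \eqref{con.v} on compact intervals. The admissible $s$ form an open subset of a Fr\'echet space. By Baire's theorem, it remains to show that $\mathcal G_{i,j}$ is dense in it.

It suffices to approximate an admissible $s$ that vanishes for $v\ge v_1$, for some $v_1$. Let $\xi=F^Tdz_i$, and let $\nu=\xi/|\xi|$, evaluated at $v=v_1$. Choose a cutoff $0\le\phi\le1$ on $S$, supported in the chart and equal to $1$ on $O_i$. For $V>v_1+1$, choose a cutoff $0\le\phi_V\le1$ in $v$, supported in $[v_1,V+1]$ and equal to $1$ on $[v_1+1,V]$, with derivatives bounded independently of $V$. Put
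\[
s'=s+\epsilon\,m(v)\phi_V(v)\phi(\theta)\,(2\nu\otimes\nu-\go).
\]
Since $|m'|\le m/8$, we have $s'\to s$ in $\cS_m^0$ as $\epsilon\to0$, uniformly in $V$. Fix a small $\epsilon>0$. Then $s'$ is admissible, and Lemma \ref{lem:h} holds for it with constants independent of $V$.

Over $O_i$, the vector $\nu$ is an eigenvector of $s'$ for $v\ge v_1$, with eigenvalue $\epsilon m\phi_V$. By \eqref{eq.xi}, $\xi$ stays parallel to $\nu$, and for the data $s'$ we obtain
\[
\sup_{O_i}|dz_i|_{\gamma(0,V)}\le Ce^{-\epsilon M(V)},\qquad M_{s'}(V)\le C+\sqrt2\,\epsilon M(V),
\]
with $C$ independent of $V$. Since $\sqrt2/2<1$ and $M(V)\to\infty$, we conclude that $s'\in\mathcal G_{i,j}$ for large $V$. \qed

\end{document}
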